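\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bbG}{\bar{\mathbf{G}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\grp}[1]{\langle #1\rangle}
\newcommand{\m}{^{-1}}
\renewcommand{\phi}{\varphi}

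\title{Recognizing relatively hyperbolic groups that split}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reduce two recognition problems for relatively hyperbolic groups to the corresponding problems for marked peripheral subgroups, with no assumption on splittings or torsion. As a consequence, the isomorphism problem is solvable for all groups that are hyperbolic relative to virtually polycyclic subgroups, and a group that is hyperbolic relative to abelian subgroups is determined by its finite Dehn fillings. If there is no splitting over a finite or parabolic subgroup, any cofinal sequence of Dehn fillings determines the group, and a solution to the word problem suffices to decide isomorphism. The main tool is a shortening argument made effective by compactness.
\end{abstract}

\section{Introduction}

\subsection{Rigidity with respect to Dehn fillings}

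\paragraph{The question.}
Let $G$ be a finitely generated group that is hyperbolic relative to infinite subgroups $P_1,\dots,P_k$, and let $\cP$ be the set of their conjugacy classes. A \emph{Dehn filling} of $(G,\cP)$ is the quotient of $G$ by the normal closure of subgroups $N_i\lhd P_i$, equipped with the images of the $P_i$. It is \emph{finite} if each $N_i$ has finite index in $P_i$. A sequence of fillings is \emph{cofinal} if no non-trivial element of $P_i$ lies in $N_i$ infinitely often. How much of $(G,\cP)$ do its fillings remember?

Throughout, splittings are relative to $\cP$. The pair is \emph{non-elementary} if $G$ is not finite, virtually cyclic, or one of the $P_i$. Dahmani and Guirardel \cite[Theorems 1, 3 and 5.2]{DG18} proved that cofinal sequences of fillings distinguish non-elementary pairs under three conditions. There must be no splitting over a finite subgroup, none over a parabolic subgroup, and none over a non-parabolic subgroup that is maximal among virtually cyclic subgroups with infinite center. The third condition can be removed.

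\begin{thmi}[see Theorem \ref{thm:fill1}]\label{A}
Let $(G,\cP)$ and $(G',\cP')$ be non-elementary, with no splitting over a finite or parabolic subgroup. If they have cofinal sequences of Dehn fillings that are termwise isomorphic, then $(G,\cP)\simeq(G',\cP')$.
\end{thmi}

Neither of the other two conditions can be dropped. For finite subgroups this is observed in \cite{DG18}, and for parabolic ones see Example \ref{ex}. We show next that the only obstruction lies in the peripheral subgroups.

\paragraph{Markings.}
A \emph{marking} of a group is a finite list $\cM=(U_1,\dots,U_m)$ of finite tuples of elements. An isomorphism of marked groups must send each $U_j$ to a conjugate of $U'_j$, the conjugator depending on $j$. Let $C_n(P)$ be the intersection of the subgroups of index at most $n$ in $P$. A class $\cC$ of infinite, finitely generated, residually finite groups has \emph{trivial marked genus} if marked groups $P,P'$ in $\cC$ are isomorphic whenever the marked groups $P/C_n(P)$ and $P'/C_n(P')$ are isomorphic for infinitely many $n$.

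\begin{thmi}[see Theorem \ref{thm:fill2} and Corollary \ref{cor:fill}]\label{B}
Let $(G,\cP)$ and $(G',\cP')$ have their peripheral subgroups in a class with trivial marked genus, for instance the class of infinite finitely generated abelian groups. If they have the same finite Dehn fillings up to isomorphism, then $(G,\cP)\simeq(G',\cP')$.
\end{thmi}

\subsection{The isomorphism problem}

\paragraph{Earlier work.}
The isomorphism problem was solved for hyperbolic groups by Sela, Dahmani, Groves and Guirardel \cite{Sel95,DGr08,DG11}, and for toral relatively hyperbolic groups in \cite{DGr08}. These solutions rest on algorithms for equations. Dahmani and Guirardel \cite[Theorem 5]{DG18} used fillings to treat the groups satisfying their three conditions, when the peripheral subgroups are residually finite.

The strongest result that allows splittings is due to Dahmani and Touikan \cite{DT19}. They treat virtually torsion-free groups whose peripheral subgroups lie in a class $\cC$ of residually finite groups. They require that $\cC$ be hereditarily algorithmically tractable with algorithmically bounded torsion, that congruences effectively separate torsion in the outer automorphism groups, and that the isomorphism problem and the mixed Whitehead problem be solvable in $\cC$. They verify all this for nilpotent groups. They ask about virtually polycyclic groups, and about removing the hypothesis on torsion. (Residual finiteness of hyperbolic groups would have removed it, but a counterexample has been announced \cite{OAI26}.)

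\paragraph{The general solution.}
The last two of these requirements together amount to the \emph{marked isomorphism problem} in $\cC$: given finite presentations of two groups in $\cC$ with markings, decide whether the marked groups are isomorphic. Nothing else is needed.

\begin{thmi}[see Theorem \ref{thm:iso}]\label{C}
Let $\cC$ be a class of infinite finitely presented groups with solvable marked isomorphism problem. Then the marked isomorphism problem is solvable for the pairs $(G,\cP)$ that are hyperbolic relative to groups in $\cC$.
\end{thmi}

The input consists of finite presentations of $G$ and the $P_i$, the inclusions, and the marking, which may be empty. A group is hyperbolic relative to itself, so the hypothesis of Theorem \ref{C} is necessary as well as sufficient. We make no such claim for the unmarked problem alone.

\begin{thmi}[see Corollary \ref{cor:vpc}]\label{D}
There is an algorithm that takes finite presentations of two groups, each hyperbolic relative to some virtually polycyclic subgroups, and decides whether they are isomorphic.
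\end{thmi}

If there are no splittings over finite or parabolic subgroups, the hypothesis on the peripheral subgroups can be weakened further.

\begin{thmi}[see Theorem \ref{thm:wp}]\label{E}
Isomorphism is decidable for finitely presented non-elementary pairs $(G,\cP)$ with no splitting over a finite or parabolic subgroup, given generators of the $P_i$ and a solution to the word problem in $G$.
\end{thmi}

Residual finiteness of the $P_i$ provides such a solution \cite[Corollary 6.6]{DG18}, so this contains \cite[Theorem 5]{DG18}. The last section of \cite{DG18} shows that the result fails without a solution to the word problem.

\paragraph{How the proofs go.}
Consider the acylindrical actions of $G$ on hyperbolic spaces, with fixed constants, whose displacement cannot be decreased by an automorphism. Their distance functions satisfy a recursively enumerable list of piecewise linear conditions. If $G$ is one-ended, the shortening argument shows that these conditions are incompatible with infinite displacement. By compactness, finitely many of them already bound the displacement, and linear programming finds the bound (Section \ref{sec:short}).

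An isomorphism $G\to G'$ can therefore be taken of bounded length in the relative metric. Replacing its peripheral letters by variables gives one of finitely many maps from $G$ to amalgams of $G'$. The Bass--Serre trees of these amalgams tell us which questions to ask about the peripheral subgroups (Section \ref{sec:lift}). Splittings over finite groups are handled by slide moves (Section \ref{sec:finite}).

No equations are solved and no JSJ decomposition is computed. For $k=0$ we get a proof of the main theorem of \cite{DG11} that does not use Makanin's algorithm. The method gives no bound on running time.

\paragraph{Sources of the ideas.}
Limit trees are due to Bestvina and Paulin \cite{Pau91}, and the shortening argument to Rips and Sela \cite{RS94}. See \cite{RW19} for torsion and \cite{GH19} for acylindrical actions. The uniform geometry of fillings is the key to \cite{DG18}, and \cite{GM18} shows that absence of splittings persists in fillings. Touikan \cite{Tou18} detects acylindrical splittings from the word problem, by a different method and in the absence of $2$-torsion. Peripheral letters are treated as variables in \cite{Dah09}, and slides over finite groups are used in \cite{DG11}. The reduction of the mixed Whitehead problem to an orbit problem follows the nilpotent case in \cite{DT19}.

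\tableofcontents

\section{Relatively hyperbolic groups}

\subsection{Structures and their fillings}

A \emph{structure} $\bG$ consists of a finitely generated group $G$, infinite subgroups $P_1,\dots,P_k$ relative to which it is hyperbolic, and a marking $U_1,\dots,U_m$. We allow $k=0$, $m=0$ and $G=P_1$. A \emph{morphism} $\bG\to\bG'$ is a homomorphism that sends each $P_i$ isomorphically onto a conjugate of $P'_{\sigma(i)}$, for some bijection $\sigma$, and each $U_j$ to a conjugate of $U'_j$. An isomorphism is a bijective morphism. We write $(\bG;U)$ for $\bG$ with a tuple $U$ added to its marking.

A \emph{splitting} of $\bG$ is an action on a simplicial tree, without inversion or global fixed point, in which each $P_i$ and each $\grp{U_j}$ is elliptic. It is an \emph{$N$-splitting} if its edge stabilizers have order at most $N$. The structure is \emph{one-ended} if it has no splitting over a finite subgroup.

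Let $\Aut_0(\bG)$ be the group of automorphisms that restrict to a conjugation on each $P_i$ and each $\grp{U_j}$. Let $\cE$ consist of the elements of the $P_i$, the entries of the $U_j$, and the products of two entries of the same $U_j$. By Serre's lemma, the $P_i$ and $\grp{U_j}$ are elliptic in a tree as soon as all elements of $\cE$ are.

The same terms apply to a Dehn filling $\bbG$, with quotient map $\pi:G\to\bar G$, although its peripheral subgroups may be finite. Every element of $\Aut_0(\bG)$ preserves $\ker\pi$. A statement holds for \emph{deep} fillings if it holds whenever the $N_i$ avoid some finite set of non-trivial elements. In particular it then holds for $\bG$ itself.

Fix a finite symmetric generating set $S$ of $G$ containing generating sets $S_i$ of the $P_i$. Let $\Gamma$ be the Cayley graph for the alphabet $S\sqcup P_1\sqcup\dots\sqcup P_k$, and $|g|$ the corresponding \emph{relative length}. A $P_i$-edge of a cycle is \emph{isolated} if no other $P_i$-edge of the cycle lies in the same left coset of $P_i$. We use the following facts.

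\begin{itemize}
\item[(F1)] Call an element \emph{loxodromic} if it has infinite order and is not parabolic. Its centralizer is then virtually cyclic. A subgroup with no loxodromic element is finite or parabolic. Any other subgroup is virtually cyclic or contains a free group of rank two. The family of the $P_i$ is almost malnormal. See \cite{Osi06} and \cite[Lemma 2.3]{DG18}.

\item[(F2)] There are integers $\delta,M\ge1$ such that $\Gamma$ is $\delta$-hyperbolic in the four-point sense, and the label of an isolated $P_i$-edge in a cycle of length $n$ has $S_i$-length at most $Mn$ \cite[Theorem 1.7, Lemma 2.27]{Osi06}. They are explicit in terms of a finite relative presentation and its isoperimetric constant.

\item[(F3)] Deep fillings are injective on any given finite set and satisfy $\bar P_i=P_i/N_i$. They are relatively hyperbolic, with a common isoperimetric constant for the induced relative presentations \cite[Theorem 1.1 and \S5]{Osi07}. We choose $\delta$ and $M$ valid for all of them. A given loxodromic element is not parabolic in deep fillings \cite[Lemma 4.5]{DG18}.

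\item[(F4)] Suppose $G$ is given by a finite presentation and the $P_i$ by generators. From a solution to the word problem in $G$, one can compute presentations of the $P_i$ and a relative isoperimetric constant \cite{DG13}. From solutions in the $P_i$, one can compute such a constant \cite{Dah08}, and hence solve the word problem in $G$ \cite[\S5.1]{Osi06}.
\end{itemize}

Every assertion of computability refers to the situation of (F4), with the word problem solved. All other assertions hold for finitely generated groups.

In a $\delta$-hyperbolic space the stable translation length satisfies
\begin{equation}\label{eq:tau}
\tau(g)\ge d(x,g^2x)-d(x,gx)-2\delta
\end{equation}
\cite[Lemme 9.2.2]{CDP}. Loxodromic elements are those with $\tau>0$ on $\Gamma$, so $g$ is loxodromic if and only if $|g^{2n}|>|g^n|+2\delta$ for some $n$. Relative length is computable, because (F2) bounds the letters of a geodesic word for $g$ in terms of $|g|_S$. Thus loxodromic elements can be enumerated.

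\subsection{Elements that almost fix a segment}\label{sec:seg}

An \emph{$(R,N)$-space} for $G$ is a $G$-set with an invariant pseudometric $d$, with values in an ordered field containing $\R$, such that:
\begin{itemize}
\item[(S1)] any two points have a midpoint;
\item[(S2)] of the three sums $d(p,q)+d(p',q')$ formed from four points, the two largest differ by at most $2$;
\item[(S3)] if $d(a,b)\ge R$, at most $N$ elements move both $a$ and $b$ by at most $100$.
\end{itemize}
Write $(p|p')_q$ for the Gromov product, and put $\beta_{p,q}(u)=d(p,uq)-d(p,q)$. Applying (S2) to $(p,p',q,uq)$, to $(p,u\m p,q,q')$ and to $(p,up,q,uq)$ gives
\begin{align}
|\beta_{p,q}(u)-\beta_{p',q}(u)|&\le2 &&\text{if }(p|p')_q>d(q,uq)+1,\label{b1}\\
|\beta_{p,q}(u)-\beta_{p,q'}(u)|&\le2 &&\text{if }(q|q')_p>d(p,up)+1,\label{b2}\\
|\beta_{p,q}(u)+\beta_{q,p}(u)|&\le2 &&\text{if }2d(p,q)>d(p,up)+d(q,uq)+2.\label{b3}
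\end{align}

Let $u$ and $v$ move both $a$ and $b$ by at most $\eta$, and let $y$ satisfy $d(a,y)+d(y,b)=d(a,b)$. Then (S2) for $(a,b,y,uy)$ gives
\begin{equation}\label{b4}
d(y,uy)\le\max\{\beta_{a,y}(u),\beta_{b,y}(u)\}+2\le\eta+2 .
\end{equation}
Assume moreover that $d(a,b)\ge8(\eta+R+3)$ and that $y$ is at distance at least $d(a,b)/4$ from both ends. Write $\beta=\beta_{a,b}$. From \eqref{b2}, \eqref{b3} and \eqref{b4} we get
\begin{equation}\label{b5}
|\beta_{a,y}(u)-\beta(u)|\le2,\qquad |\beta_{b,y}(u)+\beta(u)|\le4,\qquad |\beta(u)|-2\le d(y,uy)\le|\beta(u)|+6 .
\end{equation}
Since $\beta(uv)=\beta(u)+\beta_{u\m a,b}(v)$, inequality \eqref{b1} gives
\begin{equation}\label{b6}
|\beta(uv)-\beta(u)-\beta(v)|\le2 .
\end{equation}

\begin{lem}\label{lem:seg}
Let $W$ be a set of elements that move $a$ and $b$ by at most $\eta$, and suppose that $\grp W$ has more than $N$ elements. If $d(a,b)\ge8(4N\cdot N!\,\eta+R+3)$, then some $z\in\grp W$ commutes with $W$ and satisfies $\beta_{a,b}(z)<-90$.
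\end{lem}

\begin{proof}
All elements considered have $W$-length at most $4N\cdot N!$, so \eqref{b5} and \eqref{b6} apply to them. By \eqref{b5} and (S3) at the two quarter points, at most $N$ of them satisfy $|\beta|\le94$. The ball of radius $N$ in $\grp W$ has more than $N$ elements, so it contains some $u$ with $|\beta(u)|>94$.

Let $w\in W$. By \eqref{b6}, the commutators $[u^i,w]$ with $0\le i\le N$ satisfy $|\beta|\le10$. Two of them therefore coincide, and so $u^{N!}$ commutes with $w$. By \eqref{b6}, one of $z=u^{\pm N!}$ has $\beta(z)<-90$.
\end{proof}

\subsection{Acylindricity and short conjugators}

The constants in the next two lemmas are computed from $\delta$, $M$ and $\#S$, and so they also serve for deep fillings. Acylindricity of $\Gamma$ is known \cite[Proposition 5.2]{Osi16}; we need this uniformity.

\begin{lem}\label{lem:acyl}
One can compute $R,N$ such that $\Gamma$, with its metric divided by $\delta$, is an $(R,N)$-space.
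\end{lem}

\begin{proof}
Let $g$ move $a$ and $b$ by at most $100\delta$. By \eqref{b4} it moves each point of $[a,b]$ by at most $c=102\delta$. If $a$ and $b$ are far apart, $[a,b]$ contains an edge path $\gamma$ of length $2c+2$, from a vertex $x$ to a vertex $y$. The paths $\gamma$, $g\gamma$, $[x,gx]$ and $[y,gy]$ form a cycle of length at most $n=6c+4$.

Consider a $P_i$-edge of $[y,gy]$, lying in a coset $A$. Any other $P_i$-edge of the cycle in $A$ belongs to $\gamma$ or $g\gamma$, because $[y,gy]$ is geodesic and is at distance at least $2$ from $[x,gx]$. Deleting all these edges leaves arcs with endpoints in $A$, each of which can be closed up by an isolated edge. So the label of our edge is a product of at most $n$ labels of edges of $\gamma^{\pm1}$ and at most $n$ elements of $S_i$-length at most $Mn$. This bounds the number of possibilities for $y\m gy$.
\end{proof}

\begin{lem}\label{lem:conj}
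Given $C$, one can compute $B$ with the following properties.
\begin{enumerate}
\item Two conjugate tuples whose entries have relative length at most $C$ are conjugate by an element of relative length at most $B$.
\item If elements of relative length at most $C$ generate a subgroup of $hP_ih\m$ with more than $N$ elements, then $|h|\le B$.
\end{enumerate}
\end{lem}

\begin{proof}
For (2), the generators move the vertices $1$ and $h$ by a bounded amount. If $|h|$ were large, Lemma \ref{lem:seg} would give $z\in hP_ih\m$ with $|zh|<|h|-90\delta$. But $z$ moves $h$ by at most $1$.

For (1), let the tuples be $U$ and $h\m Uh$, and let $F=\grp U$. The entries of $U$ move $1$ and $h$ by at most $C$. If $\#F>N$ and $|h|$ is large, Lemma \ref{lem:seg} gives a shorter conjugator $zh$.

Now let $\#F\le N$. Choose the conjugator $h$ to minimize $d(F,Fh)$, and let $\gamma$ be a geodesic realizing this distance. It is enough to bound the length of $\gamma$. Each $f\in F$ moves the points of $\gamma$ by at most $c=NC+2\delta$.

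Let $y$ be a vertex of $\gamma$ at distance at least $2c+2$ from its ends. As in the previous proof, $[y,fy]$ is a side of two cycles of length at most $n=6c+4$, one before $y$ and one after $y$. Suppose a peripheral edge of $[y,fy]$ is isolated in neither. Then its coset contains an edge of $\gamma$ or $f\gamma$ before the time of $y$, and another after it. Since $\gamma$ and $f\gamma$ both go from $F$ to $Fh$, this yields a shorter path from $F$ to $Fh$, which is impossible. Hence $|y\m fy|_S\le cMn$.

If $\gamma$ is long, two such vertices $y,y'$, with $y$ before $y'$, define the same map $f\mapsto y\m fy$ on $F$. Then $z=yy'^{-1}$ centralizes $F$, and $d(F,Fzh)<d(F,Fh)$. This contradicts the choice of $h$.
\end{proof}

\section{An effective shortening argument}\label{sec:short}

This section contains the main idea of the paper.

\begin{thm}\label{thm:short}
There is a procedure, taking as input $\bG$ and integers $R,N\ge1$ and $D\ge0$, with the following two properties.
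\begin{enumerate}
\item If it stops, it produces a number $L$ as follows. Let $\bbG$ be a deep filling, and let $X$ be a real-valued $(R,N)$-space for $\bar G$ on which $\tau(g)\le D$ for all $g\in\cE$. Then $\sum_{s\in S}d(x,\alpha(s)x)\le L$ for some $x\in X$ and some $\alpha\in\Aut_0(\bG)$.
\item It stops if $\bG$ has no $N$-splitting.
\end{enumerate}
\end{thm}

\subsection{The procedure}

Let $\cX$ be the smallest set of formal expressions that contains a symbol $gx$ for each $g\in G$, and a symbol $\mu(a,b)$ for each ordered pair $a,b\in\cX$. The group $G$ acts freely on $\cX$. Consider the following conditions on unknowns $d(a,b)$, for $a,b\in\cX$.
\begin{itemize}
\item[(C1)] $d$ is an invariant pseudometric satisfying (S2), and $\mu(a,b)$ is a midpoint of $a$ and $b$.
\item[(C2)] For all $a,b$ and all distinct $g_0,\dots,g_N$, either $d(a,b)<R$, or some $g_i$ moves $a$ or $b$ by more than $100$.
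\item[(C3)] $d(a,g^2a)\le d(a,ga)+D+2$ for all $a\in\cX$ and $g\in\cE$.
\item[(C4)] $\sum_s d(a,\alpha(s)a)\ge\sum_s d(x,sx)-1$ for all $a\in\cX$ and $\alpha\in\Aut_0(\bG)$.
\end{itemize}
This is a recursively enumerable list of conditions, each a finite Boolean combination of rational linear inequalities. For $n=1,2,\dots$, the procedure decides by linear programming whether the first $n$ conditions have a real solution with $\sum_s d(x,sx)\ge n$. If they have none, it stops and returns $L=n$.

To prove (1), choose $\alpha$ and $x_0\in X$ for which $\sum_s d(x_0,\alpha(s)x_0)$ is within $1$ of the infimum over all such choices. Let $G$ act on $X$ through $\alpha$. Map $\cX$ equivariantly to $X$, sending $x$ to $x_0$ and each $\mu(a,b)$ to a midpoint. The induced pseudometric satisfies (C1) and (C4), and it satisfies (C3) by \eqref{eq:tau}. The finitely many instances of (C2) that were used involve elements that remain distinct in a deep filling. So do their images under $\alpha$, since $\alpha$ preserves $\ker\pi$. Thus the first $L$ conditions hold, and the sum is less than $L$.

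\subsection{The limit tree}

We turn to (2). Assume that $\bG$ has no $N$-splitting and that the procedure never stops. An ultraproduct of the solutions is a function $d$, with values in an ultrapower of $\R$, that satisfies all the conditions and for which $\lambda=\sum_s d(x,sx)$ is infinite. It makes $\cX$ an $(R,N)$-space.

All distances are $O(\lambda)$, and the standard part of $d/\lambda$ is $0$-hyperbolic. We get an equivariant map $a\mapsto\bar a$ from $\cX$ to an $\R$-tree $T$, which we take to be the convex hull of $G\bar x$. Thanks to the midpoints, the image of $\cX$ is dense in every arc. By (C3), the $P_i$ and $\grp{U_j}$ are elliptic in $T$. By (C4),
\begin{equation}\label{eq:min}
\sum_{s\in S} d_T(y,\alpha(s)y)\ge1=\sum_{s\in S} d_T(\bar x,s\bar x)\qquad(y\in T,\ \alpha\in\Aut_0(\bG)).
\end{equation}
So $G$ has no fixed point. Moreover $\bar x$ minimizes the displacement, so it lies in the minimal subtree, and $T$ is minimal.

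An element fixing $\bar a$ moves $a$ by less than $\epsilon\lambda$, for every real $\epsilon>0$. Hence, if $\bar a\ne\bar b$, all of Section \ref{sec:seg} applies to the stabilizer of $[\bar a,\bar b]$. Stabilizers of arcs and tripods are always taken pointwise.

\begin{lem}\label{lem:arcs}
Tripod stabilizers have order at most $N$. If the stabilizer of an arc has more than $N$ elements, then it is infinite and virtually cyclic, and it equals the stabilizer of every subarc.
\end{lem}

\begin{proof}
Let $C$ be a group with more than $N$ elements that fixes an arc $[\bar a,\bar b]$. Lemma \ref{lem:seg} gives a central $z\in C$ with $\beta(z)<-90$. By \eqref{b6}, $\beta(z^n)\le-88n$, so $z$ has infinite order. For $y=\mu(a,b)$, inequalities \eqref{b5} and \eqref{b6} give
\[ d(y,z^{2n}y)-d(y,z^ny)\ge88n-10 . \]
By (C3), $z$ is not parabolic. So it is loxodromic, and $C$ is virtually cyclic by (F1).

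Suppose $C$ fixes a tripod with ends $\bar a,\bar b,\bar c$. By \eqref{b1}, \eqref{b2} and \eqref{b3}, consecutive terms of
\[ \beta_{a,b}(z),\quad\beta_{a,c}(z),\quad\beta_{b,c}(z),\quad\beta_{b,a}(z),\quad-\beta_{a,b}(z) \]
differ by at most $2$. This contradicts $\beta_{a,b}(z)<-90$.

Finally, let $J\subset I$ be arcs whose stabilizers are infinite. The stabilizer of $J$ has a central element of infinite order, and some power $z$ of it fixes $I$. The fixed set of $z$ contains no tripod, so it is an interval. The stabilizer of $J$ preserves this interval and fixes $J$, so it fixes $I$.
\end{proof}

We now use Guirardel's structure theorem, in its relative form \cite[Theorem 5.1]{Gui08}. An arc is \emph{unstable} if some subarc has a larger stabilizer. The theorem concerns a minimal action of a finitely generated group, with finitely many given elliptic subgroups. It assumes that arc stabilizers satisfy the ascending chain condition, and that stabilizers of unstable arcs are finitely generated and not properly contained in a conjugate. It concludes that either the group splits, relative to the given subgroups, over the stabilizer of a tripod or an unstable arc, or the tree is a graph of actions with simplicial, axial and Seifert pieces.

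By Lemma \ref{lem:arcs} the hypotheses hold, and the first alternative would give an $N$-splitting. So $T$ is covered by an invariant family of subtrees, the \emph{pieces}, in finitely many orbits. Two pieces share at most one point, called an \emph{attaching point}, and each arc is covered by finitely many pieces. Pieces and attaching points are the vertices of a minimal simplicial tree, the \emph{skeleton}, in which the $P_i$ and $\grp{U_j}$ are elliptic \cite[\S1]{Gui08}.

No piece is a line with dense orbits. Indeed, its global stabilizer would be an extension of a metabelian group by a finite or virtually cyclic one, and would not be virtually cyclic. By (F1) it would be parabolic, hence elliptic in $T$. So each piece is simplicial or of Seifert type. The latter means that its global stabilizer, modulo the kernel of the action, acts as on the tree dual to an arational measured foliation of a compact $2$-orbifold.

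\subsection{Shortening}

\paragraph{Some piece is simplicial.}
Choose an arc $I=[\bar a,\bar b]$ that contains no branch point and no point of $G\bar x$, and such that every $g$ with $gI\cap I\ne\emptyset$ fixes $I$. The translates of $I$ are the edges of a splitting of $\bG$, so the stabilizer of $I$ has more than $N$ elements. Lemma \ref{lem:seg} gives $z$ in its center with $\beta_{a,b}(z)<-90$.

For $g\in G$, let $g_1I,\dots,g_nI$ be the translates crossed by $[\bar x,g\bar x]$, in order. Put $z_i=g_izg_i\m$ if the crossing goes from $g_i\bar a$ to $g_i\bar b$, and $z_i=g_iz\m g_i\m$ otherwise. The formula $\alpha(g)=z_1\cdots z_ng$ defines the Dehn twist about $z$, which lies in $\Aut_0(\bG)$.

Put $y=\mu(a,b)$, $y_0=x$ and $y_i=g_iy$. The points $z_1\cdots z_iy_i$ lead from $x$ towards $\alpha(g)x$, and the triangle inequality gives
\[ d(x,\alpha(g)x)\le\sum_{i=1}^n d(y_{i-1},z_iy_i)+d(y_n,gx). \]
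Suppose the $i$-th crossing goes from $g_i\bar a$ to $g_i\bar b$. Put $p=g_i\m y_{i-1}$ and $q=g_i\m gx$. Then $(p|a)_y$ and $(q|b)_y$ are of the order of $\lambda$. By \eqref{b1} and \eqref{b5}, $\beta_{p,y}(z)\le-80$. Since $(a|b)_y=0$, (S2) gives $(p|q)_y\le2$. In other words,
\[ d(y_{i-1},z_iy_i)\le d(y_{i-1},y_i)-80,\qquad d(y_{i-1},y_i)+d(y_i,gx)\le d(y_{i-1},gx)+4 . \]
The same inequalities hold for a crossing in the other direction, since $\beta_{b,y}(z\m)\le\beta(z)+6$ by \eqref{b5} and \eqref{b6}. Summing, we get $d(x,\alpha(g)x)\le d(x,gx)-76n$. Some generator has $n\ge1$, and this contradicts (C4).

\paragraph{All pieces are of Seifert type.}
Let $Y$ be a piece, $V$ its global stabilizer, and $F$ the kernel of the action of $V$ on $Y$. Then $F$ is the stabilizer of every arc of $Y$. It fixes a tripod, so $\#F\le N$. The next lemma is essentially in \cite[\S5]{RS94} and \cite{RW19}.

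\begin{lem}\label{lem:orb}
There are points $y_n\in Y$ and automorphisms $\alpha_n$ of $V$, each restricting to a conjugation on every point stabilizer, such that $d_T(y_n,\alpha_n(v)y_n)\to0$ for all $v\in V$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the orbifold. Mirrors, if any, lie in leaves, and we count them as boundary. Let $\Theta$ be the finite graph formed by the boundary, the cone points, the singularities, and the leaf segments joining such points. Every infinite half-leaf outside $\Theta$ is dense. Every non-trivial point stabilizer of $V/F$ is carried by a component of $\Theta$.

Take transverse arcs $I_n$, disjoint from $\Theta$, whose measures tend to $0$. Draw $\Theta$ and $I_n$, and draw each half-leaf issuing from a vertex of $\Theta$ or an endpoint of $I_n$ until it first meets $I_n$. This cuts $\Sigma$ into rectangles. The resulting cell decomposition $\Delta_n$ has a bounded number of cells, and each of its edges has transverse measure at most that of $I_n$.

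After passing to a subsequence, there are orbifold homeomorphisms that fix $\Theta$ and send $\Delta_1$ to $\Delta_n$. They induce automorphisms $\bar\alpha_n$ of $V/F$ that are conjugations on point stabilizers. Each $v\in V/F$ is represented by an edge loop of $\Delta_1$ based at a chosen vertex. The image of this loop in $\Delta_n$ has transverse measure tending to $0$. This gives the required convergence for $\bar\alpha_n$. The convergence persists under passing to a subsequence and under precomposition with a fixed automorphism.

The finitely presented group $V/F$ has only finitely many classes of extensions by $F$. So, after passing to a subsequence and replacing $\bar\alpha_n$ by $\bar\alpha_n\bar\alpha_1\m$, these automorphisms lift to automorphisms $\alpha_n$ of $V$. The point stabilizers $V_p$ are finitely generated and fall into finitely many conjugacy classes. Up to a conjugation, $\alpha_n$ induces the identity on $V_p/F$, which leaves finitely many possibilities on $V_p$. Pass to a further subsequence and replace $\alpha_n$ by $\alpha_n\alpha_1\m$.
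\end{proof}

If $T=Y$, the lemma contradicts \eqref{eq:min}. Otherwise, apply it to one piece $Y$ in each orbit. For an attaching point $p\in Y$, the group $V_p$ is an edge stabilizer of the skeleton, so it has more than $N$ elements. Hence $p$ is its only fixed point in $Y$.

Choose $c_p\in V$ such that $\alpha_n$ is conjugation by $c_p$ on $V_p$, and such that $c_{vp}=\alpha_n(v)c_pv\m$ for all $v\in V$. Then $c_pp$ is the only point of $Y$ fixed by $\alpha_n(V_p)$. The generators of $\alpha_n(V_p)$ move $y_n$ by amounts tending to $0$, so $d_T(y_n,c_pp)\to0$ for each $p$.

Fix an attaching point $p_0$. For $g\in G$, let $p_0,p_1,\dots,p_l=gp_0$ be the attaching points on the geodesic from $p_0$ to $gp_0$ in the skeleton. Write $(p_{i-1},p_i)=(g_ip,g_iq)$ with $p,q$ in one of the chosen pieces, and put $z_i=g_ic_p\m c_qg_i\m$. The formula $\alpha(g)=z_1\cdots z_lg$ defines the standard extension of the $\alpha_n$ to the graph of groups given by the skeleton. It is an automorphism, and it is a conjugation on the stabilizer of each point of $T$. So it lies in $\Aut_0(\bG)$. We have
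\[ d_T(p_0,\alpha(g)p_0)\le\sum_{i=1}^l d_T(p_{i-1},z_ip_i). \]
Each term has the form $d_T(c_pp,c_qq)$, and so tends to $0$ as $n\to\infty$. This contradicts \eqref{eq:min} and completes the proof of Theorem \ref{thm:short}. \qed

\subsection{Detecting splittings over finite groups of bounded order}

\begin{cor}\label{cor:Nsplit}
One can decide whether $\bG$ has an $N$-splitting. If it has none, then its deep fillings have none.
\end{cor}

\begin{proof}
If there is an $N$-splitting, one is found by enumerating presentations of $G$. Suppose there is none; we show how to certify this.

An $N$-splitting with edges of length $1000$ is a $(2000,N)$-space on which $\cE$ is elliptic. So Theorem \ref{thm:short} produces a bound $L'$ with the following property. If a deep filling has an $N$-splitting, it has one with a vertex $x$ whose combinatorial length function $\ell(g)=d(x,gx)$ satisfies $\ell(g)\le L'|g|_S$. Such an $\ell$ satisfies the following recursively enumerable conditions, each involving finitely many of its values:
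\begin{itemize}
\item $\ell$ is a Lyndon length function with integral Gromov products;
\item $\ell(g^2)\le\ell(g)$ for all $g\in\cE$, and $\ell(g^2)>\ell(g)$ for some $g\in S\cup SS$;
\item no $N+1$ distinct elements fix the same edge of a segment $[x,gx]$.
\end{itemize}
By Chiswell's construction \cite{Chi76}, a function on $G$ satisfying all of them would give an $N$-splitting of $\bG$. The functions bounded by $L'|\cdot|_S$ form a compact set. Hence finitely many of the conditions are already contradictory, and a search finds them. They involve finitely many elements of $G$, so they also rule out $N$-splittings of deep fillings.
\end{proof}

\section{Lifting isomorphisms}\label{sec:lift}

We now have a bound in the relative metric. This section deals with the peripheral letters, which remain unbounded.

\subsection{A finite list of lifts}

\begin{dfn}
A \emph{lift} from $\bG$ to $\bG'$ consists of a bijection $\sigma$, homomorphisms $P'_l\to\hat P_l$ to some groups $\hat P_l$, and a homomorphism $\hat\phi:G\to\hat G$. Here $\hat G$ is the pushout of $G'$ and the $\hat P_l$ along the $P'_l$. We require that $\hat\phi(P_i)$ be conjugate into $\hat P_{\sigma(i)}$, and that $\hat\phi(U_j)$ be conjugate to $U'_j$.

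The lift \emph{realizes} an isomorphism of fillings $\phi:\bbG\to\bbG'$ with the same $\sigma$ if the quotient map $G'\to\bar G'$ extends to $r:\hat G\to\bar G'$ with $r(\hat P_l)\subset\bar P'_l$ and $r\hat\phi=\phi\pi$.
\end{dfn}

\begin{prop}\label{prop:list}
There is a procedure, which stops if $\bG$ is one-ended, and whose output is a finite list of lifts with the following property. Every isomorphism between deep fillings of $\bG$ and $\bG'$ is realized by a lift in the list, after precomposition with an element of $\Aut_0(\bG)$.
\end{prop}

\begin{proof}
Run Theorem \ref{thm:short} with the constants $R,N$ of $\bG'$, and with $D$ equal to twice the maximal length of an entry of the $U'_j$. Assume that it stops. An isomorphism $\phi$ gives an action on the relative Cayley graph of $\bar G'$ to which the theorem applies. After precomposing $\phi$, we have a computable bound on the relative lengths of the $\phi(s)$. By Lemma \ref{lem:conj}, we also have a bound on elements $h_i,k_j$ such that $\phi(\bar P_i)=h_i\bar P'_{\sigma(i)}h_i\m$ and $\phi(U_j)=k_jU'_jk_j\m$.

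Write the $\phi(s)$, $h_i$ and $k_j$ as words of bounded length. Replace each letter from $\bar P'_l$ by a new variable, and call $Z_l$ the set of these variables. We obtain words $\hat\phi(s)$, $\hat h_i$ and $\hat k_j$. For $l=\sigma(i)$, define $r:P'_l*P_i*F(Z_l)\to\bar P'_l$ as the quotient map on $P'_l$, as $p\mapsto h_i\m\phi(p)h_i$ on $P_i$, and by giving each variable its value. Let $\hat P_l$ be the quotient of this free product by the words of length at most $B$ in $\ker r$, where $B$ is chosen below. Put $\hat\phi(p)=\hat h_ip\hat h_i\m$ for $p\in P_i$.

We need $\hat\phi$ to respect the finitely many relators of a relative presentation of $G$, and to satisfy $\hat\phi(U_j)=\hat k_jU'_j\hat k_j\m$. This asks that finitely many words be trivial in $\hat G$. They have length at most some computable $n$, and they are trivial in $\bar G'$. We claim that $B=n(M+1)^n$ suffices, where $M$ is the constant of $\bG'$.

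Regard such a word as a cyclic product of letters of $S'$ and of \emph{syllables}, a syllable being a word in the generators of one $\hat P_l$. It defines a cycle in the relative Cayley graph of $\bar G'$, with one peripheral edge for each syllable. Let $n'$ be the current length of the word.

If no syllable is isolated, choose two syllables in the same coset, joined by an arc that is as short as possible. Close this arc with one edge in that coset. By minimality, every peripheral edge of the new cycle is isolated. So (F2) shows that one of two moves is always possible.
\begin{itemize}
\item Some syllable has the same value as a word in $S'_l$ of length at most $Mn'$. Replace it by that word, using a relator of $\hat P_l$.
\item Two syllables from the same $\hat P_l$ are separated by a word in $S'$ that has the same value as a word in $S'_l$ of length at most $Mn'$. Substitute the latter, and merge the two syllables.
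\end{itemize}
Each move lowers the number of syllables and multiplies the length by at most $M+1$. After at most $n$ moves we reach a word in $S'$. Every equality between words in $S'$ that we have used has bounded length, so it holds in $G'$ when the filling is deep. This proves the claim.

There are finitely many possibilities for $\sigma$, for the words, and for the sets of relators. We list those for which such a bounded reduction exists. This can be tested with the word problem in $G'$.
\end{proof}

\subsection{The tree of a lift}

Consider the following properties of a lift.
\begin{itemize}
\item[(L1)] Each map $P'_l\to\hat P_l$ is injective.
\item[(L2)] The map $\hat\phi$ is injective.
\item[(L3)] No loxodromic element of $G$ is sent into a conjugate of some $\hat P_l$.
\item[(L4)] Tuples in $P'_l$ that are conjugate in $\hat P_l$ are conjugate in $P'_l$.
\end{itemize}
All four hold if the lift realizes an isomorphism $\bG\to\bG'$, because $r$ is then a retraction.

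Assume (L1)--(L3). Then $\hat G$ is an amalgam, and $G$ acts on its Bass--Serre tree $\hat T$. This tree is bipartite. Its \emph{core} vertices are the cosets of $G'$, and its \emph{peripheral} vertices are the cosets of the $\hat P_l$. By almost malnormality in $G'$, an infinite subgroup fixes at most one peripheral vertex. Let $w_i$ be the one fixed by $P_i$.

By (L3) and (F1), the stabilizer in $G$ of a peripheral vertex is finite or parabolic. It follows that the stabilizer of $w_i$ is $P_i$, and that every peripheral vertex with infinite stabilizer is a translate of some $w_i$. Each $\grp{U_j}$ fixes a core vertex.

\begin{prop}\label{prop:core}
Assume (L1)--(L3). Assume also that $G$ and $G'$ are non-elementary, that $\bG$ has no splitting over a finite or parabolic subgroup, and that each $U'_j$ generates $G'$. Then $\hat\phi$ is conjugate to a homomorphism $\phi':G\to G'$ that sends each $P_i$ into a $G'$-conjugate of $P'_{\sigma(i)}$, and each $U_j$ to a $G'$-conjugate of $U'_j$.
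\end{prop}

\begin{proof}
Edge stabilizers are finite or parabolic, so $G$ fixes a vertex. This is a core vertex, since $G$ contains a loxodromic element. The group $P_i$ fixes the edge at this vertex that points towards $w_i$. This edge ends at $w_i$, since $P_i$ fixes no other peripheral vertex. Finally, $\hat\phi(U_j)$ generates a conjugate of $G'$, and such a conjugate fixes only one vertex.
\end{proof}

\subsection{Diagrams}

In general, we record the action on $\hat T$ by a finite amount of data.

\begin{dfn}
A \emph{diagram} of a lift consists of the following.
\begin{itemize}
\item[(D1)] A finite connected bipartite graph, with vertices $1,\dots,k$ on one side; a finitely presented group $A_v$ for each vertex $v$ on the other side; and, for each edge $e$ joining $i$ to $v$, tuples $X_e$ in $P_i$ and $Y_e$ in $A_v$ of equal length. Let $\Pi$ be the groupoid generated by the $P_i$, the $A_v$ and arrows $t_e$, subject to $t_eY_et_e\m=X_e$.
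\item[(D2)] An identification of $G$ with the group of loops of $\Pi$ at a base vertex. Under it, each inclusion $P_i\subset G$ must be conjugate in $\Pi$ to the natural map, and each $U_j$ to a tuple $W_j$ in some $A_v$.
\item[(D3)] Homomorphisms $\psi_v:A_v\to G'$ and $\hat\theta_i:P_i\to\hat P_{\sigma(i)}$, and elements $a_e\in G'$ and $q_e\in\hat P_{\sigma(i)}$, such that
\[ X'_e:=a_e\psi_v(Y_e)a_e\m\ \text{ lies in }P'_{\sigma(i)},\qquad \hat\theta_i(X_e)=q_eX'_eq_e\m . \]
The homomorphism $\Pi\to\hat G$ given by the $\psi_v$, the $\hat\theta_i$ and $t_e\mapsto q_ea_e$ must restrict on $G$ to a conjugate of $\hat\phi$. Each $\psi_v(W_j)$ must be conjugate to $U'_j$ in $G'$.
\end{itemize}
\end{dfn}

When the groups are finitely presented, these requirements are witnessed by finitely many equalities. So a diagram can be found by enumeration if one exists.

\begin{prop}\label{prop:diagram}
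If $\bG$ is one-ended, every lift satisfying (L1)--(L4) has a diagram.
\end{prop}

\begin{proof}
Start with the minimal $G$-invariant subtree of $\hat T$, or with a fixed vertex if there is one. Its edge stabilizers are infinite, so its peripheral vertices are translates of the $w_i$. The group $P_i$ fixes the path from $w_i$ to this subtree, so this path has length at most one. Add the orbits of these paths.

Each $\grp{U_j}$ fixes the path from a core vertex to the enlarged subtree. If this path arrives at a peripheral vertex, add the orbit of its last edge. We obtain a cocompact subtree in which each $\grp{U_j}$ fixes a core vertex, and whose peripheral vertices are exactly the translates of the $w_i$.

The quotient is a bipartite graph of groups, with vertex groups $P_i$ and $G_v$. The inclusion in $\hat T$ gives the data (D3), with $G_v$ in place of $A_v$, as follows. For each vertex $w$ of the quotient, choose a representative and write it as the translate of a standard vertex of $\hat T$ by $c_w\in\hat G$. The maps $\psi_v$ and $\hat\theta_i$ are $c_w\m\hat\phi(\cdot)c_w$. If $g_e\in G$ is the element attached to $e$, then $c_i\m\hat\phi(g_e)c_v$ sends the standard core vertex to a neighbour of the standard vertex of $\hat P_{\sigma(i)}$. So it has the form $q_ea_e$.

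The tuples $\psi_v(W_j)$ and $U'_j$ are conjugate in $\hat G$. Following the corresponding fixed path in $\hat T$, we pass from one to the other by conjugations in $G'$, and by conjugations in $\hat P_l$ between tuples of $P'_l$. By (L4), they are conjugate in $G'$.

It remains to make the data finite. Each $G_v$ is generated by its incident edge groups together with a finite set \cite[\S1]{Gui08}, which we take to contain the relevant $W_j$. Present $G$ using these finite sets, all elements $y$ of the edge groups, the $P_i$ and the $t_e$. Eliminate each $y$ by means of its relation $t_eyt_e\m=x$, where $x\in P_i$. What remains is a presentation relative to the $P_i$ with finitely many generators. As $G$ is finitely presented relative to the $P_i$, finitely many of its relators suffice. They involve finitely many of the $y$. Reinstate these as generators to form the tuples $Y_e$, and let $A_v$ be presented by the retained relators of $G_v$.
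\end{proof}

A diagram gives markings $\cM_i=(X_e)_e$ of $P_i$ and $\cM'_i=(X'_e)_e$ of $P'_{\sigma(i)}$, where $e$ runs over the edges at $i$. Suppose we have marked isomorphisms $\theta'_i:(P_i,\cM_i)\to(P'_{\sigma(i)},\cM'_i)$, say with $\theta'_i(X_e)=q'_eX'_eq_e'^{-1}$. Then the $\psi_v$, the $\theta'_i$ and $t_e\mapsto q'_ea_e$ define a morphism $\phi':\bG\to\bG'$. We say that $\phi'$ is \emph{assembled} from the $\theta'_i$.

\begin{prop}\label{prop:assemble}
Consider a lift that has a diagram and realizes an isomorphism $\phi:\bbG\to\bbG'$ of deep fillings.
\begin{enumerate}
\item The marked groups $(\bar P_i,\cM_i)$ and $(\bar P'_{\sigma(i)},\cM'_i)$ are isomorphic.
\item If $\phi'$ is assembled from marked isomorphisms with $\theta'_i(N_i)=N'_{\sigma(i)}$, then $\phi'$ induces an isomorphism $\bbG\to\bbG'$.
\end{enumerate}
\end{prop}

\begin{proof}
The map $r\hat\theta_i$ induces a map $\theta_i$ on $\bar P_i$ that is conjugate to the restriction of $\phi$. Its image is a conjugate of $\bar P'_{\sigma(i)}$ contained in $\bar P'_{\sigma(i)}$. By finiteness or almost malnormality, it is all of $\bar P'_{\sigma(i)}$. Since $\theta_i(X_e)=r(q_e)X'_er(q_e)\m$, this proves (1).

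For (2), let $\bar\Pi$ be obtained from $\Pi$ by replacing each $P_i$ with $\bar P_i$. Its group of loops is $\bar G$. Put
\[ \gamma_i=\theta_i\m\theta'_i\in\Aut(\bar P_i),\qquad b_e=\theta_i\m\bigl(q'_e\,r(q_e)\m\bigr)\in\bar P_i . \]
Then $\gamma_i(X_e)=b_eX_eb_e\m$. So the identity on the $A_v$, the $\gamma_i$, and $t_e\mapsto b_et_e$ define an endomorphism $\gamma$ of $\bar\Pi$. It is an automorphism, with inverse given by the $\gamma_i\m$ and $t_e\mapsto\gamma_i\m(b_e\m)t_e$. Comparing on generators, we see that the map induced by $\phi'$ is conjugate to $\phi\gamma$.
\end{proof}

\section{Splittings over finite groups}\label{sec:finite}

Fix $N$. In this section $\bG$ may also be a deep filling, whose peripheral subgroups then have more than $N$ elements.

A \emph{description} of $\bG$ is a decomposition of $G$ as a finite graph of groups with edge groups of order at most $N$, in which a conjugate of each $P_i$ and of each $U_j$ is placed in a vertex group. We record an edge by two tuples, placed at its ends, which list its group in the same order.

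The \emph{vertex structure} $\bG_v$ is the vertex group $G_v$, with the peripheral subgroups and all the tuples placed at $v$. It is indeed a structure, since $G_v$ is relatively quasiconvex \cite[\S3]{GL15}, and $G_v$ is finitely presented if $G$ is. A description is \emph{maximal} if no $\bG_v$ has an $N$-splitting. It is \emph{reduced} if no edge with distinct endpoints carries the whole group of one of them.

By relative accessibility \cite[Theorem 2.20 and \S3.3]{GL17}, every structure has, for $N$ large, a reduced description whose vertex structures are one-ended. We call it a \emph{Stallings--Dunwoody description}.

Let $E$ be a tuple placed at $v$, and let $f$ be an edge with an end at $v$, such that $E$ is not one of the tuples of $f$. Suppose that $E$ is conjugate in $G_v$ to a tuple whose entries lie in the tuple of that end. A \emph{slide} replaces $E$ by the corresponding tuple at the other end of $f$. If $E$ was an end of an edge, that end is reattached accordingly.

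The result is a description of $\bG$ with the same vertex groups. Every new tuple takes its entries from one of the original edge tuples. Hence slides produce only finitely many descriptions, and these are determined by the answers to finitely many conjugacy questions in the $G_v$.

Two descriptions \emph{match} if, for some isomorphism of their graphs and some reordering of the edge groups, corresponding vertex structures are isomorphic.

\begin{lem}\label{lem:slide}
Let $\Lambda$ and $\Lambda'$ be reduced maximal descriptions of $\bG$ and $\bG'$. Then $\bG\simeq\bG'$ if and only if some description obtained from $\Lambda$ by slides matches $\Lambda'$.
\end{lem}

\begin{proof}
A matching gives an isomorphism of graphs of groups, and hence an isomorphism of structures.

Conversely, identify $\bG'$ with $\bG$. By maximality, each vertex group of one description is elliptic in the Bass--Serre tree of the other. So the two trees are reduced trees in the same deformation space. If $G$ is elliptic or virtually cyclic, they are isomorphic. Otherwise the deformation space is irreducible, and it is non-ascending because edge groups are finite. Any two reduced trees in such a space are related by slides of edges \cite[\S7]{GL07}.

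Once the trees agree, each $P_i$ is placed at the only vertex it fixes. Two placements of $U_j$ are joined by a path in the subtree fixed by $\grp{U_j}$, and we slide $U_j$ along this path.
\end{proof}

\section{Rigidity theorems}

The \emph{$n$-th characteristic filling} is the one given by $N_i=C_n(P_i)$. If the $P_i$ are residually finite, these fillings form a cofinal sequence.

\begin{lem}\label{lem:onelift}
Let $\bG$ be one-ended, and let $\phi_n:\bbG_n\to\bbG'_n$ be isomorphisms between cofinal sequences of fillings. After passing to a subsequence and precomposing with elements of $\Aut_0(\bG)$, all the $\phi_n$ are realized by one lift, which satisfies (L1)--(L3). It also satisfies (L4) if the fillings are characteristic and the $P'_l$ lie in a class with trivial marked genus.
\end{lem}

\begin{proof}
The lift comes from Proposition \ref{prop:list}. An element contradicting (L1) or (L2) would die in infinitely many fillings. An element contradicting (L3) would be parabolic in infinitely many $\bar G_n$, against (F3).

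If tuples $V,V'$ of $P'_l$ are conjugate in $\hat P_l$, then they are conjugate in infinitely many $P'_l/C_n(P'_l)$. So the markings $(S'_l,V)$ and $(S'_l,V')$ of $P'_l$ are isomorphic. An isomorphism between them is inner, since it sends $S'_l$ to a conjugate of itself.
\end{proof}

\begin{thm}\label{thm:fill1}
Let $\bG$ and $\bG'$ be unmarked and non-elementary, with no splitting over a finite or parabolic subgroup. Let $\phi_n:\bbG_n\to\bbG'_n$ be isomorphisms between cofinal sequences of fillings. Then there is an isomorphism $\bG\to\bG'$ that induces infinitely many of the $\phi_n$, up to precomposition with elements of $\Aut_0(\bG)$.
\end{thm}

\begin{proof}
Lemma \ref{lem:onelift} and Proposition \ref{prop:core} give an injective map $\phi':G\to G'$ that sends peripheral subgroups to parabolic ones. After the allowed modifications, it induces infinitely many $\phi_n$.

The maps $\phi_n\m$ are then isomorphisms between fillings of $(\bG';\phi'(S))$ and $(\bG;S)$. The same two results give an injective map $\psi:G'\to G$ that sends peripheral subgroups to parabolic ones, and such that $\psi\phi'$ is inner. So $\psi$ is onto, and both maps are bijective. By almost malnormality they match the peripheral subgroups.
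\end{proof}

\begin{thm}\label{thm:fill2}
Let the peripheral subgroups of $\bG$ and $\bG'$ lie in a class with trivial marked genus. If their $n$-th characteristic fillings are isomorphic for infinitely many $n$, then $\bG\simeq\bG'$.
\end{thm}

\begin{proof}
First let both structures be one-ended. The lift of Lemma \ref{lem:onelift} has a diagram, by Proposition \ref{prop:diagram}. By Proposition \ref{prop:assemble}(1) and the hypothesis on the class, there are marked isomorphisms $\theta'_i$. They send $C_n(P_i)$ onto $C_n(P'_{\sigma(i)})$. So the assembled morphism $\phi'$ induces isomorphisms of infinitely many characteristic fillings, and in particular it is injective.

Apply this to the inverses of these isomorphisms, for the structures $(\bG';\phi'(S))$ and $(\bG;S)$. We get an injective morphism $\psi$ such that $\psi\phi'$ is inner. Hence $\phi'$ is an isomorphism.

In general, take Stallings--Dunwoody descriptions $\Lambda$ and $\Lambda'$, with a common $N$. For $n$ large, filling their vertex groups gives reduced descriptions of the $n$-th characteristic fillings. These are maximal, by Corollary \ref{cor:Nsplit}.

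Suppose two tuples $E,E'$ of $G_v$ become conjugate in infinitely many fillings. The one-ended case, applied to $(\bG_v;S_v,E)$ and $(\bG_v;S_v,E')$ with $S_v$ a generating tuple, shows that they are conjugate in $G_v$. So, for $n$ large, the filled description admits the same sequences of slides as $\Lambda$.

Apply Lemma \ref{lem:slide} to the fillings. The same slid description, graph isomorphism and reordering give a matching for infinitely many $n$. By the one-ended case, they give a matching before filling. Hence $\bG\simeq\bG'$.
\end{proof}

\begin{cor}\label{cor:fill}
Theorem \ref{B} holds.
\end{cor}

\begin{proof}
We pass to characteristic fillings by the counting argument used for \cite[Theorem 1]{DG18}. For $n$ large, the $n$-th characteristic filling of $G$ has exactly $k$ classes of peripheral subgroups \cite[Lemma 3.13]{DG18}, and it is isomorphic to a finite filling $G'/K'$. So $k\le k'$, and $k=k'$ by symmetry.

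The groups $P'_l/(K'\cap P'_l)$ are then isomorphic to the groups $P_i/C_n(P_i)$, in some order. This forces $C_n(P'_l)\subset K'$, whence $\prod_i[P_i:C_n(P_i)]\le\prod_l[P'_l:C_n(P'_l)]$. By symmetry equality holds. So $K'\cap P'_l=C_n(P'_l)$, and $G'/K'$ is the $n$-th characteristic filling. Theorem \ref{thm:fill2} now applies.

It remains to check that finitely generated abelian groups have trivial marked genus. A marking of such a group $A$ amounts to a single tuple $U$. By compactness, the hypothesis gives an isomorphism $\theta:\hat A\to\hat A'$ of profinite completions with $\theta(U)=U'$. Let $A_0$ be the set of elements of $A$ that have a non-zero multiple in $\grp U$, and define $A'_0$ likewise. Since $\hat A'/A'$ is torsion-free, $\theta(A_0)\subset A'_0$, and equality holds by symmetry. Finally, $A_0$ and $A'_0$ have free complements, and these have the same rank.
\end{proof}

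\begin{ex}\label{ex}
Let $F$ and $F'$ be non-isomorphic finitely generated nilpotent groups with isomorphic profinite completions (see \cite[\S1.1]{DG18}). Put
\[ P=(F*\Z)\times\grp c,\qquad G=\grp{P,a,b\mid[a,b]=c}, \]
with $c$ of infinite order, and define $P'$ and $G'$ from $F'$. The pairs $(G,P)$ and $(G',P')$ are relatively hyperbolic \cite{Dah03}. They are one-ended, because $\grp{a,b}$ is one-ended relative to $[a,b]$. An isomorphism between the profinite completions of $P$ and $P'$ that fixes $c$ matches their finite Dehn fillings. But $P\not\simeq P'$, as one sees by dividing by the center and applying Grushko's theorem. So parabolic splittings must be excluded in Theorem \ref{A}.
\end{ex}

\section{Solution to the isomorphism problem}

\subsection{When peripheral subgroups are given}

Let $\cC$ be as in Theorem \ref{C}. The marked isomorphism problem contains the conjugacy problem for tuples, by adding a generating tuple to both markings. In particular it contains the word problem, so (F4) applies.

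\begin{prop}\label{prop:oneend}
There is a procedure that takes two structures with peripheral subgroups in $\cC$ and, if it stops, correctly says whether they are isomorphic. It stops if both are one-ended.
\end{prop}

\begin{proof}
We first construct a finite list of morphisms $\bG\to\bG'$ that contains an isomorphism if there is one.

Run Proposition \ref{prop:list}. For each lift, search simultaneously for a diagram and for a failure of one of (L1)--(L4). Such a failure can be detected when it occurs: equality and conjugacy in finitely presented groups are semi-decidable, loxodromic elements can be enumerated, and conjugacy of tuples in $P'_l$ is decidable. If $\bG$ is one-ended, one of the searches succeeds by Proposition \ref{prop:diagram}.

If a failure is found, discard the lift. If a diagram is found, decide for each $i$ whether $(P_i,\cM_i)\simeq(P'_{\sigma(i)},\cM'_i)$. If some answer is negative, discard the lift. Otherwise find marked isomorphisms by enumeration, and add the assembled morphism to the list. By Proposition \ref{prop:assemble} for the trivial fillings, a lift that realizes an isomorphism is not discarded, and it contributes an isomorphism.

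It remains to decide whether a listed morphism $\phi'$ is bijective. Construct in the same way a list of morphisms $\psi:(\bG';\phi'(S))\to(\bG;S)$. Each $\psi\phi'$ is inner, so we can conjugate $\psi$ to get $\psi\phi'=\mathrm{id}$. If $\phi'$ is bijective, these two structures are isomorphic, so some listed $\psi$ is bijective. Thus $\phi'$ is bijective if and only if $\phi'\psi=\mathrm{id}$ for some listed $\psi$. The word problem decides this.
\end{proof}

\begin{thm}\label{thm:iso}
One can decide whether two structures with peripheral subgroups in $\cC$ are isomorphic.
\end{thm}

\begin{proof}
Enumerate all $N$, and all descriptions $\Lambda$ of $\bG$ and $\Lambda'$ of $\bG'$. This is done by enumerating presentations, and using the word problem to check that edge groups embed. For each triple $(N,\Lambda,\Lambda')$, run the following in parallel.

Check that both descriptions are reduced and maximal, using Corollary \ref{cor:Nsplit}, and abandon the triple if they are not. Compute all descriptions obtained from $\Lambda$ by slides. The conjugacy questions that arise are put to Proposition \ref{prop:oneend}, with a generating tuple added to the marking. Then use the same proposition to test whether one of these descriptions matches $\Lambda'$.

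By Lemma \ref{lem:slide}, any branch that finishes gives the correct answer. A branch in which $\Lambda$ and $\Lambda'$ are Stallings--Dunwoody descriptions does finish, because all the structures it compares are one-ended.
\end{proof}

\begin{thm}\label{thm:wp}
Let $\bG$ and $\bG'$ be unmarked, non-elementary and finitely presented, with no splitting over a finite or parabolic subgroup. Given solutions to the word problem in $G$ and $G'$, one can decide whether $\bG\simeq\bG'$.
\end{thm}

\begin{proof}
Run Proposition \ref{prop:list}. For each lift, search for a failure of (L1)--(L3), or for a map $\phi'$ as in Proposition \ref{prop:core}, together with the conjugators. One of the searches succeeds. If the lift realizes an isomorphism, applying $r$ shows that $\phi'$ is conjugate to it.

For each $\phi'$ found, do the same for $(\bG';\phi'(S))$ and $(\bG;S)$, and normalize the resulting maps $\psi$ so that $\psi\phi'=\mathrm{id}$. If $\bG\simeq\bG'$, then $\phi'\psi=\mathrm{id}$ for some pair. Conversely, such a pair consists of mutually inverse maps that send peripheral subgroups to parabolic ones. It therefore gives an isomorphism of structures.
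\end{proof}

\subsection{Virtually polycyclic peripheral subgroups}

The \emph{congruence topology} on $\GL_d(\Z)$ is defined by the kernels of the reductions modulo integers $q$. For a $\Q$-subgroup $\mathsf A$ of $\GL_d$, we write $\mathsf A(q)$ for the kernel in $\mathsf A(\Z)$. We use the following results, in which $P$ is virtually polycyclic.
\begin{itemize}
\item[(P1)] Isomorphism of virtually polycyclic groups is decidable, and generators of $\Aut(P)$ can be computed \cite{Seg90}.
\item[(P2)] The holomorph $P\rtimes\Aut(P)$ embeds in some $\GL_d(\Z)$ \cite{Weh74}.
\item[(P3)] A virtually solvable subgroup of $\GL_d(\Z)$ is virtually polycyclic. It is closed in the congruence topology, which induces its profinite topology \cite[Chapters 2 and 4]{Seg83}. A product of two subgroups of $P$ is closed in the profinite topology \cite{LW79}.
\item[(P4)] Let $\mathsf A$ be a $\Q$-group given by equations, with an explicit rational representation. One can decide whether two rational vectors lie in the same orbit of $\mathsf A(\Z)$, and one can compute a finite generating set of the stabilizer of a rational vector in $\mathsf A(\Z)$ \cite{GS80}.
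\end{itemize}

Let $P\le\GL_d(\Z)$ be virtually polycyclic, and let $\cN$ be its normalizer in $\GL_d(\Z)$. Put
\[ \Omega=\{(p_1\nu,\dots,p_m\nu): p_j\in P,\ \nu\in\cN\}\le\GL_d(\Z)^m , \]
and let $\mathsf A$ be the Zariski closure of $\Omega$. The group $\Omega$ need not be arithmetic. The next lemma is a substitute.

\begin{lem}\label{lem:closed}
The group $\Omega$ is finitely generated. For every subgroup $H\le\mathsf A(\Z)$, the set $\Omega H$ is closed in the congruence topology of $\mathsf A(\Z)$.
\end{lem}

\begin{proof}
Let $P^0$ be the intersection of $P$ with the identity component of its Zariski closure. It is triangularizable. The group $\cN$ permutes the $d$ diagonal characters of $P^0$, whose common kernel $Q$ is unipotent. So a finite index subgroup $\cN_0$ of $\cN$ acts trivially on $P^0/Q$ and on $P/P^0$. It follows that $[\cN_0,\cN_0]$ acts trivially on $P/Q$.

Let $\mathsf U$ be the Zariski closure of $Q$. Then $Q$ has finite index in $\mathsf U(\Z)$, so by (P3) it contains some $\mathsf U(q)$. Let $\mathsf B$ be the $\Q$-subgroup of those $(b_1,\dots,b_m)\in\mathsf A$ such that
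\[ [b_1,p]\in\mathsf U\ \text{ for all }p\in P,\qquad b_jb_1\m\in\mathsf U\ \text{ for all }j . \]
Since $\cN$ normalizes $P$ and $\mathsf U$, the group $\Omega$ normalizes $\mathsf B$. So $\mathsf B$ is normal in $\mathsf A$. It contains the diagonal copy of $[\cN_0,\cN_0]$. Hence $\Omega/(\Omega\cap\mathsf B)$ is virtually solvable, and so is $\mathsf A/\mathsf B$.

If $(b_j)\in\mathsf B(q)$, then the elements $[b_1^{\pm1},p]$ and $b_jb_1\m$ lie in $\mathsf U(q)\subset P$. So $b_1\in\cN$, and we conclude that $\mathsf B(q)\subset\Omega$.

Let $\rho$ be a $\Q$-representation of $\mathsf A$ with kernel $\mathsf B$. For a suitable lattice, $\rho(\mathsf A(\Z))$ consists of integer matrices, so it is virtually polycyclic. As $\Omega\cap\mathsf B$ has finite index in the finitely generated group $\mathsf B(\Z)$, the group $\Omega$ is finitely generated.

Put $\Omega_q=\Omega\cap\mathsf A(q)$ and $H_q=H\cap\mathsf A(q)$. The set $\Omega H$ is a finite union of two-sided translates of $\Omega_qH_q$. Since $\mathsf B(q)\subset\Omega_q$,
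\[ \Omega_qH_q=\mathsf A(q)\cap\rho\m\bigl(\rho(\Omega_q)\rho(H_q)\bigr). \]
This set is closed, by (P3) and the continuity of $\rho$ for the congruence topologies.
\end{proof}

\begin{prop}\label{prop:poly}
The marked isomorphism problem is solvable for virtually polycyclic groups.
\end{prop}

\begin{proof}
By (P1) we may assume that we have two markings $\cM$ and $\cM'$ of one group $P$, each with $m$ tuples, and that we know generators of $\Aut(P)$. If a marked isomorphism exists, enumeration finds it. We describe a certificate that none exists.

Enumerate the triples consisting of:
\begin{itemize}
\item a homomorphism $\iota:P\to\GL_d(\Z)$;
\item a finite set $\Sigma\subset\GL_d(\Z)^m$ containing generators of $\iota(P)^m$ and, for each generator $\alpha$ of $\Aut(P)$, an element $(\nu,\dots,\nu)$ such that $\nu\iota(\cdot)\nu\m=\iota\alpha$;
\item a $\Q$-subgroup $\mathsf A\le\GL_d^m$ containing $\Sigma$, given by equations.
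\end{itemize}
Let $\GL_d^m$ act on lists of $m$ tuples of matrices, the $j$-th factor conjugating the $j$-th tuple. If the markings are isomorphic, some element of $\grp\Sigma$ sends $\iota(\cM)$ to $\iota(\cM')$.

Use (P4) to decide whether some $g\in\mathsf A(\Z)$ sends $\iota(\cM)$ to $\iota(\cM')$. If there is none, the markings are not isomorphic. If there is one, find it, and compute generators of the stabilizer $H$ of $\iota(\cM)$ in $\mathsf A(\Z)$. Then search for $q$ such that $g\notin\grp\Sigma H$ modulo $q$. Such a $q$ also shows that the markings are not isomorphic.

Suppose the markings are not isomorphic. Take $\iota$ from (P2), take $\Sigma$ generating the corresponding group $\Omega$, and take $\mathsf A$ to be its Zariski closure. No element of $\Omega$ sends $\iota(\cM)$ to $\iota(\cM')$. So either $g$ does not exist, or $g\notin\Omega H$. In the second case Lemma \ref{lem:closed} provides $q$.
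\end{proof}

\begin{cor}\label{cor:vpc}
Given finite presentations of two groups that are hyperbolic relative to virtually polycyclic subgroups, one can decide whether they are isomorphic. The same holds if the groups carry markings.
\end{cor}

\begin{proof}
Finite and virtually cyclic groups can be removed from the peripheral structure. The remaining peripheral subgroups, with presentations, can be computed from a presentation of the group, and every isomorphism preserves them up to conjugacy \cite[Theorem 6.9, Lemma 6.11]{DG18}. Now apply Theorem \ref{thm:iso} and Proposition \ref{prop:poly}.
\end{proof}

\end{document}
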